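\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}

\def\QQ{\mathbf{Q}}\def\ZZ{\mathbf{Z}}\def\CC{\mathbf{C}}\def\FF{\mathbf{F}}\def\AA{\mathbf{A}}
\def\bG{\mathbf{G}}\def\bH{\mathbf{H}}\def\bE{\mathbf{E}}\def\bT{\mathbf{T}}\def\bR{\mathbf{R}}\def\bm{\mathbf{m}}
\def\cO{\mathcal{O}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cI{\mathcal{I}}\def\cK{\mathcal{K}}
\def\cW{\mathcal{W}}\def\cX{\mathcal{X}}\def\cR{\mathcal{R}}\def\cV{\mathcal{V}}\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}\def\cP{\mathcal{P}}\def\cM{\mathcal{M}}
\def\Zb{\overline{\ZZ}_p}\def\ga{\mathfrak{a}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\tr}{tr}
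\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Spec}{Spec}

\title{The main conjecture for odd two-dimensional Artin representations and ordinary modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $p$ be an odd prime and fix an isomorphism $\overline{\QQ}_p\cong\CC$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $\FF$. Write $\QQ_\infty$ for the cyclotomic $\ZZ_p$-extension of $\QQ$, and put $\Gamma=\Gal(\QQ_\infty/\QQ)$ and $\Lambda=\cO[[\Gamma]]$. Consider an odd, irreducible, two-dimensional Artin representation $\rho$ of $G_\QQ$, with character $\chi$. It comes from a newform of weight one \cite{KW}. Greenberg and Vatsal \cite{GV} study it under the following assumption.

\medskip
\noindent{\bf Hypothesis A:} {\em The image of $\rho$ has order prime to $p$, and $\rho|_{G_{\QQ_p}}$ is the sum of two distinct characters $\varepsilon$ and $\varepsilon'$.}
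\medskip

They attach two elements of $\Lambda$ to the choice of $\varepsilon$. The first, $\theta^{al}_{\chi,\varepsilon}$, generates the characteristic ideal of the dual $X_{\chi,\varepsilon}(\QQ_\infty)$ of a Selmer group. They prove that this module is torsion. The second, $\theta^{an}_{\chi,\varepsilon}$, is the weight one specialization of the two-variable $p$-adic $L$-function of a Hida family. Since $\rho$ has no critical values, it has no interpolation property, and it was not known in general to be nonzero. They conjecture that the two elements generate the same ideal. We prove this.

\begin{mainthm}\label{thm1}
Assume Hypothesis A. Then $\theta^{an}_{\chi,\varepsilon}$ is nonzero and generates the characteristic ideal of $X_{\chi,\varepsilon}(\QQ_\infty)$ in $\Lambda$.
\end{mainthm}

\begin{maincor}\label{cor2}
Let $\varphi$ be a character of $\Gamma$ of finite order. Then $\varphi(\theta^{an}_{\chi,\varepsilon})=0$ if and only if both $\varphi$ and $\varepsilon'$ are trivial.
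\end{maincor}

Theorem \ref{thm1} is a limit of main conjectures in higher weight, and we prove those too. Let $f=\sum a_nq^n$ be an ordinary $p$-stabilized newform of weight $k\ge2$, tame level $M$ and arbitrary character. Let $T_f$ be a lattice in its Galois representation. As a $G_{\QQ_p}$-module, it has a submodule $T_f^+$ of rank one with unramified quotient $T_f^-$.

\medskip
\noindent{\bf Hypothesis B:} {\em The representation $T_f/\varpi$ of $G_\QQ$ is absolutely irreducible, and the characters $T_f^+/\varpi$ and $T_f^-/\varpi$ of $G_{\QQ_p}$ are distinct.}
\medskip

Let $\omega$ be the Teichm\"uller character and let $0\le t\le p-2$. Put $\cA=T_f\otimes\omega^t\otimes\QQ_p/\ZZ_p$, with quotient $\cA^-$ at $p$. Let $S_{f,t}\subset H^1(\QQ_\infty,\cA)$ consist of the classes which are unramified outside $p$ and whose image in the cohomology of $\cA^-$ is unramified at $p$. Let $\theta^{an}_{f,t}\in\Lambda$ be the $p$-adic $L$-function which interpolates the values $L(f\otimes\omega^t\varphi,1)$, normalized by the canonical periods \cite{MTT,EPW}.

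\begin{mainthm}\label{thm3}
Assume Hypothesis B. Then, for every $t$, the element $\theta^{an}_{f,t}$ generates the characteristic ideal of the Pontryagin dual of $S_{f,t}$ in $\Lambda$.
\end{mainthm}

Kato \cite{Ka} proved one divisibility in theorem \ref{thm3}, up to a power of $p$ unless the Galois image is large. Skinner and Urban \cite{SU} proved the other when $f$ has trivial character, $k\equiv2\pmod{p-1}$, $t=0$, and the residual representation is ramified at a prime exactly dividing $M$. Their hypotheses were weakened by Wan \cite{Wan}, by Burungale, Castella and Skinner \cite{BCS}, and recently in \cite{Xu,HR}. These works concern forms with trivial character. They rely on the non-vanishing modulo $p$ of anticyclotomic $L$-values, which requires a self-dual representation. Theorem \ref{thm3} allows any character, any branch and any Galois image compatible with Hypothesis B. It applies, for example, to all Dirichlet twists of an ordinary elliptic curve with irreducible $p$-torsion.

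For $\rho$ unramified at $p$, Maksoud \cite{Mak} deduced from Kato's theorem that $\theta^{al}_{\chi,\varepsilon}$ divides $\theta^{an}_{\chi,\varepsilon}$ in $\Lambda[1/p]$. He also showed that the conjecture in weight one follows from the conjecture in higher weight. But no twist of the reduction of such a $\rho$ by a power of $\omega$ has determinant $\omega$, so the self-dual results do not apply.

The proof has two parts. The first is a weak non-vanishing theorem: if finitely many Selmer groups vanish at a point, then the $p$-adic $L$-function does not vanish there. We use Klingen Eisenstein series on $U(n,n)$, as Skinner and Urban do for $n=2$, but we let $n$ be large. Their Fourier coefficients then involve products of many theta series. Such products span almost all modular forms modulo $p$, so the Eisenstein series is nonzero modulo $p$ for a geometric reason. If the $L$-function vanishes, the first nonzero series in this tower is cuspidal, and Ribet's method \cite{Ri} gives a Selmer class.

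The second part turns this statement about supports into an equality. We add variables coming from characters of $p$-power order ramified at auxiliary primes. The Euler factor at such a prime forces a simple zero of both the analytic and the algebraic $L$-function. Comparing the divisors through these zeros determines all multiplicities. No Euler system is used, and neither is any earlier case of the main conjecture.

Several ideas are borrowed. The pullback construction is due to Garrett and Shimura \cite{Sh}, and we twist it as in \cite{BS,SU}. The use of a first nonzero term is modelled on Rallis's tower property for theta lifts. The choice of auxiliary primes follows Kolyvagin and Mazur--Rubin \cite{MR}, in the ultrafilter language of Sweeting \cite{Sw}. Tame variables for $p$-adic $L$-functions appear in Kriz--Nordentoft \cite{KN}. Their limits along an ultrafilter are used in a 2026 preprint of OpenAI on the Birch--Swinnerton-Dyer formula, where they make Selmer determinants prime to $p$, as in our lemma \ref{vert} (see \cite[\S9.1.1]{Xie}).

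Sections 2 and 3 contain the second part of the proof, and sections 4--6 the first. Section 7 passes from large weight to arbitrary weight.

\section{Selmer groups and $L$-functions with auxiliary variables}

Until section 7, $f$ has weight $k\ge4$ and satisfies Hypothesis B. We write $\rho$ for its Galois representation, $\nu$ for its character and $\epsilon$ for the cyclotomic character. Frobenius elements are arithmetic, so $\det\rho=\nu\epsilon^{k-1}$. The notation $a\sim b$ means that $a$ and $b$ differ by a unit. We enlarge $\cO$ whenever convenient.

Choose an odd prime $r\nmid Mp$. Let $\sigma_r$ be an element of the wild inertia group at $r$ which corresponds to $1+r$ under local class field theory. Choose two imaginary quadratic fields $K,K'$, of prime discriminants $-d,-d'$, in which every prime dividing $2Mpr$ splits. Let $\chi_K,\chi_{K'}$ be their characters, and let $\Sigma$ be the set of primes dividing $2Mrdd'$. In section 5 we will specify a finite Galois extension $F_0/\QQ$, unramified outside $\Sigma\cup\{p\}$. It contains $K$, $K'$, $\mu_p$ and the field cut out by $\overline\rho$.

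There is an element $\sigma_0\in G_{F_0\QQ^{ab}}$ such that $\rho(\sigma_0)$ has eigenvalues $\alpha^{\pm1}$ with $1\ne\alpha\in1+p\ZZ_p$. Indeed, the Lie algebra of $\rho(G_\QQ)$ is the sum of a space of scalars and the Lie algebra of the commutator subgroup. Inertia at $p$ gives an element with eigenvalues $k-1$ and $0$, and its second component has eigenvalues $\pm(k-1)/2$.

\medskip
{\bf (a) Auxiliary primes.} Fix a non-principal ultrafilter on the positive integers $N$. All limits over $N$ are taken along it. Let $\bG$ be the group of sequences in $G_\QQ$. By taking limits, $\rho$ and $\epsilon$ become representations of $\bG$.

An {\em auxiliary prime} is a sequence $\ell=(\ell_N)$ of primes whose Frobenius $\sigma_\ell\in\bG$ acts trivially on $\mu_{p^\infty}$, acts as $\sigma_r$ on $F_0$, and satisfies $\rho(\sigma_\ell)=\rho(\sigma_0)^j$ for some $j\ge1$. In particular $\ell_N\to1$ in $\ZZ_p$. Let $\iota_\ell\in\bG$ be a generator of tame inertia.

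For a finite set $Q$ of auxiliary primes, put
\[
R_Q=\Lambda[[X_\ell:\ell\in Q]]=\cO[[\Gamma\times\ZZ_p^Q]],\qquad \cX_Q=\Spec R_Q .
\]
Let $\Psi_N$ be the tautological character of the maximal pro-$p$ extension of $\QQ$ inside $\QQ(\mu_{p^\infty},\mu_{\ell_N}:\ell\in Q)$. Its values lie in a quotient of $R_Q$, where $\Psi_N(\iota_\ell)=1+X_\ell$. The kernels of these quotient maps tend to zero, so the $\Psi_N$ have a limit $\Psi:\bG\to\Gamma\times\ZZ_p^Q$. We choose $\sigma_\ell$ so that the $\ell$-coordinate of $\Psi(\sigma_\ell)$ is trivial. We write $Q\ell$ for $Q\cup\{\ell\}$, and identify $\cX_Q$ with the divisor $X_\ell=0$ of $\cX_{Q\ell}$.

Call $Q$ {\em large} if the elements $\Frob_q$, for $q\in\Sigma\cup\{p\}$, have linearly independent images in $\ZZ_p^Q$. Large sets exist. To see this, let $H_0$ be the kernel of the action of $G_{F_0}$ on $\rho\oplus\epsilon$. Then $H^1(G_\QQ/H_0,\QQ_p(1))=0$, because the centre of the Lie algebra acts nontrivially. So the Kummer characters of the primes $q$ remain independent on $H_0$. These characters give the images of $\Frob_q$, and it suffices to choose the $\sigma_\ell$ suitably in $\sigma_0H_0\sigma_r$.

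Suppose that $Q$ is large. A prime divisor $D$ of $\cX_Q$ is {\em special at} $q\in\Sigma$ if it has characteristic zero and $\Psi(\Frob_q)$ is constant on it, that is, algebraic over $\cO$. This happens for at most one $q$.

\medskip
{\bf (b) Selmer complexes.} Put $V=T_f\otimes\omega^t\Psi$. We consider modules $W$ of two kinds:
\[
W=V(i)\otimes\chi\qquad\text{and}\qquad W=(\det V)^{\pm1}(i)\otimes\chi,\qquad\text{with }\chi\in\{1,\chi_K,\chi_{K'}\}.
\]
For the first kind, $W^+$ comes from $T_f^+$. For the second, $W^+$ is $W$ if $W$ is even and $0$ if $W$ is odd. The dual $W^*(1)$ is given the orthogonal submodule.

At level $N$, form the Selmer complex \cite{Ne} with local condition $W^+$ at $p$, the unramified condition attached to $W^{I_q}$ at $q\in\Sigma$, and no condition at the $\ell_N$. It is perfect, has Euler characteristic zero, and is represented by free modules of rank bounded independently of $N$. Taking limits of the matrices gives a perfect complex $\cC_Q(W)$ over $R_Q$. Let $C_Q(W)$ be its determinant if it is generically acyclic, and $0$ otherwise.

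A {\em point} is a homomorphism $x:R_Q\to A$ making $A$ a finite module, where $A$ is the valuation ring of a local field $\kappa$, with maximal ideal $\ga$. Points are dense in every prime divisor. The groups $H^i(\cC_Q(W)\otimes_x\kappa)$ are obtained from the Selmer groups modulo $\ga^j$ at level $N$ by taking limits, first over $N$ and then over $j$. For fixed $j$ those groups have bounded order, so local and global duality pass to the limit. Classes in $H^1$ are represented by cocycles on $\bG$ with values in $W_x=W\otimes_x\kappa$. Put
\[
h_W(x)=\dim_\kappa H^1(\cC_Q(W)\otimes_x\kappa),
\]
and let $h_W(D)$ be its value at a general point of $D$.

Call $x$ {\em regular} for $W$ if the following hold:
\begin{itemize}
\item $W_x$ has no local cohomology at $Q$;
\item $W_x^+$ and $W_x/W_x^+$ have no $H^0$ or $H^2$ at $p$;
\item if $\kappa$ has characteristic $p$, then $W_x$ has no local cohomology at $\Sigma$.
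\end{itemize}
Near a regular point, $\cC_Q(W)$ is given by a square matrix in degrees $1$ and $2$. Its $H^1$ at $x$ is the usual Selmer group, and $h_W(x)=h_{W^*(1)}(x)$ by the Greenberg--Wiles formula. If $Q$ is large, then $\Psi(G_{\QQ_p})$ has rank two. So a general point of $D$ is regular for all $W$, unless some $X_\ell$ vanishes on $D$. In that case it is still regular for $V$.

In the limit, the local complex at $\ell$ is the Koszul complex of $\sigma_\ell-1$ and $\iota_\ell-1$ on $W$. A local cocycle $c$ is given by $u=c(\sigma_\ell)$ and $v=c(\iota_\ell)$, subject to
\begin{equation}\label{kos}
(\iota_\ell-1)u=(\sigma_\ell-1)v .
\end{equation}
Put $E_\ell(W)=\det(1-\sigma_\ell\mid W)$. On $X_\ell=0$, the complexes $\cC_{Q\ell}(W)$ and $\cC_Q(W)$ differ by the complex $W\xrightarrow{\sigma_\ell-1}W$.

\medskip
{\bf (c) $L$-functions.} Let $\Omega^\pm$ be periods which make the two parts of the modular symbol of $f$ integral and primitive. Here symbols take values in the $\cO$-dual of the polynomials of degree at most $k-2$. Let $m=\prod_{\ell\in Q}\ell_N$. The symbol defines a measure on $\ZZ_p^\times\times(\ZZ/m)^\times$ \cite{MTT}. Let $L_{Q,N}$ be the integral of $(\omega^t\Psi_N)^{-1}$, and let $L_Q\in R_Q$ be the limit. Thus $L_\emptyset\sim\theta^{an}_{f,t}$.

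Put $\psi=\omega^t\Psi\epsilon^{k-2}$. Where $\psi$ specializes to a Dirichlet character of conductor $p^sm$ with $s\geq1$, the value of $L_{Q,N}$ is
\begin{equation}\label{interp}
\pm\, a_p^{-s}(p^sm)^{k-2}\,G(\psi^{-1})\,\frac{(k-2)!\,L(f\otimes\psi,k-1)}{(2\pi i)^{k-1}\Omega^\pm},
\end{equation}
where $G$ is the Gauss sum. The Euler product converges at $k-1$, so $L_\emptyset\neq0$. The Hecke relation at $\ell_N$, together with (b), gives
\begin{equation}\label{norm}
L_{Q\ell}\big|_{X_\ell=0}\sim E_\ell(V)\,L_Q,\qquad C_{Q\ell}(W)\big|_{X_\ell=0}\sim E_\ell(W)\,C_Q(W).
\end{equation}

Let $f^\dagger$ be the twist of $f$ by the inverse of the prime-to-$p$ part of $\nu$. After an automorphism of $R_Q$, the module $V^*(1)$ is the module $V$ for $f^\dagger$ and a suitable branch. By the functional equation \cite[I.17]{MTT}, the two $L$-functions then differ by a unit of $R_Q[1/p]$.

\section{From non-vanishing to the main conjecture}

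For an integer $n$, let $\cW_K$ be the list of modules
\[
V(i)\otimes\chi\quad(0\le i\le n),\qquad (\det V)(i)\otimes\chi\quad(0\le i\le 2n),\qquad \chi\in\{1,\chi_K\}.
\]
The following result is proved in sections 4--6.

\begin{prop}\label{key}
There are integers $n,k_0$ and a field $F_0$, depending only on $M,p,\FF,r,K$, with the following property. Suppose that $k\ge k_0$, that $Q$ is large, and that $D$ is a prime divisor of $\cX_Q$ on which no $X_\ell$ vanishes. If $D$ is special at a prime $q_0\mid2Mrd$, suppose that $q_0\ne d$ and that $|\det V_x(\Frob_{q_0})|\le q_0$ for some $\overline\QQ_p$-valued point $x$ of $D$. If $h_W(D)=0$ for all $W\in\cW_K$, then $L_Q$ does not vanish on $D$.
\end{prop}

We take $n,k_0,F_0$ large enough for both $K$ and $K'$, and assume $k\ge k_0$. In characteristic zero we may also apply the proposition to $f^\dagger$. By duality, this replaces the list by
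\[
V(-i)\otimes\chi\quad(0\le i\le n),\qquad(\det V)^{-1}(2+i)\otimes\chi\quad(0\le i\le2n),
\]
and reverses the inequality at $q_0$. So we have four lists. Let $\cW$ be their union. At least one list is available for every $D$ on which no $X_\ell$ vanishes. All four are available if such a $D$ has characteristic zero and is not special. The only module of the first kind common to all four is $V$.

Let $\bH\subset\bG$ be the kernel of the action on $F_0,\rho,\epsilon$ and $\Psi$. Suppose that $X_\ell(x)\neq0$ for some $\ell\in Q$. Then $\iota_\ell$ is central in $\bG/\bH$ and acts on $W_x$ by a scalar different from $1$. Hence a nonzero class restricts nontrivially to $\bH$, and its values on $\bH$ span $W_x$.

We adjoin primes as follows. Let $\sigma=\sigma_0^j\iota\eta$, where $\iota$ is a product of $\ZZ_p$-powers of the $\iota_\ell$ and $\eta\in\bH$. Apply the Chebotarev theorem to $\sigma\sigma_r$ for each $N$. We get an auxiliary prime whose Frobenius agrees with $\sigma$ on $\rho$, on $\Psi$, and on any finite set of cocycles. We always take $\Psi(\iota)\ne1$.

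\begin{lemma}\label{vert}
There is a large set $Q_1$ such that $L_Q$ and all $C_Q(W)$, for $W\in\cW$, are prime to $\varpi$, whenever $Q$ is obtained from $Q_1$ by adjoining primes as above.
\end{lemma}

\begin{proof}
Start with a large $Q$ and let $D$ be the divisor $\varpi=0$. Adjoining a prime does not increase any $h_W(D)$, because $E_\ell(W)$ is prime to $\varpi$. Suppose that $h=h_W(D)>0$. We show that it can be lowered.

Choose $\gamma=\Psi(\iota)\in\ZZ_p^Q$, not a $p$-th power, and a regular point $x\in D$ with $\gamma(x)=1$ and $h_W(x)=h$. This is possible because there are infinitely many hypersurfaces $\gamma=1$. Choose nonzero Selmer classes $c$ for $W_x$ and $b$ for $W_x^*(1)$. These two modules are absolutely irreducible and not isomorphic, so $(c,b)(\bH)$ spans their sum. A quadratic form which vanishes on an additive group vanishes on its span. Hence we can choose $\sigma=\sigma_0\iota\eta$ with $\langle c(\sigma),b(\sigma)\rangle\ne0$. Note that $\sigma$ acts trivially on $W_x$. Adjoin a corresponding prime $\ell$.

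Let $\mathcal S=H^1(\cC_{Q\ell}(W)\otimes_x\kappa)$. This is the Selmer group with no condition at $\ell$. Global reciprocity with $b$ gives $\langle v,b(\sigma)\rangle=0$ on $\mathcal S$.

Suppose that $h$ has not dropped. For $\mu\in\kappa$, consider a formal curve through $x$ with $X_\ell=s$ and $\gamma=1+\mu s$. Over $\kappa[[s]]$, the module $H^1$ has rank at least $h$. By (\ref{kos}), it specializes to a subspace of $\mathcal S$ of dimension at least $h$ on which $u=\mu v$. So $\langle u,b(\sigma)\rangle=0$ on that subspace. Letting $\mu\to\infty$, we find that the equations $v=0$ and $\langle u,b(\sigma)\rangle=0$ define a subspace of dimension at least $h$. But $v=0$ defines the original Selmer group, which has dimension $h$ and contains $c$. This is a contradiction.

Thus we can make all $h_W(D)$ vanish. Proposition \ref{key} then shows that $\varpi\nmid L_Q$.
\end{proof}

From now on $Q$ is as in lemma \ref{vert}.

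\begin{lemma}\label{dich}
Let $D$ be a prime divisor of $\cX_Q$ of characteristic zero, and let $W\in\cW$ satisfy $h_W(D)>0$. Assume that $W=V$ or that no $X_\ell$ vanishes on $D$. Then there are a general point $x\in D$ and an auxiliary prime $\ell$ with the following property.

For every prime divisor $D'\supset D$ of $\cX_{Q\ell}$, we have $h_{W'}(D')\le h_{W'}(D)$ for all $W'\in\cW$. Moreover, either $h_W(D')<h_W(D)$, or $D'$ contains a prime divisor $Y\neq D$ of $\cX_Q$ through $x$ such that, in the local ring of $\cX_{Q\ell}$ at $Y$:
\begin{itemize}
\item $C_{Q\ell}(W')$ is a regular parameter if $W'$ is of the same kind as $W$, and a unit otherwise;
\item $L_{Q\ell}$ is a regular parameter if $W$ is of the first kind, and a unit otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
Each component of $D\cap\{\varpi=0\}$ has dimension $\#Q\ge2$. So the $\gamma\in\ZZ_p^Q$ which equal $1$ on it form a subgroup of smaller rank. Choose $\gamma=\Psi(\iota)$ outside all these subgroups. According to the kind of $W$, put
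\[
\sigma=\sigma_0^j\iota,\quad e=\alpha^j\gamma-1\qquad\text{or}\qquad \sigma=\sigma_0\iota^{p^j},\quad e=\gamma^{p^j}-1 .
\]
The zero locus of $e$ on $D$ is a nonempty divisor with no component of characteristic $p$. Infinitely many components occur as $j$ varies. So we can choose $j$ and a zero $x$ of $e$, of characteristic zero, outside any given proper closed subset of $D$. We take $x$ regular, with the generic values of the $h_{W'}$, and on no component of the divisor of $L_Q\prod C_Q(W')$ other than $D$.

Now $1$ is a simple eigenvalue of $\sigma$ on $W_x$. Choose nonzero Selmer classes $c$ for $W_x$ and $b$ for $W_x^*(1)$. Multiplying $\sigma$ by an element of $\bH$, we arrange that $c(\sigma)$ and $b(\sigma)$ are nonzero in the $\sigma$-coinvariants. Adjoin a corresponding prime $\ell$. No $E_\ell(W')$ vanishes on $D$, so the inequalities follow by semicontinuity.

Let $Y$ be a component through $x$ of $D'\cap\{e=0\}$. Suppose first that $X_\ell$ vanishes on $Y$. Then $Y$ is a component of the divisor $e=0$ of $\cX_Q$, and that divisor is reduced. Near $x$, the factor $E_\ell(W')$ is a unit times $e$ if $W'$ is of the same kind as $W$, and a unit otherwise. So the assertions about $Y$ follow from (\ref{norm}).

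Otherwise, choose a formal curve in $Y$ through $x$ on which $X_\ell\neq0$. Along it, the $\sigma$-coinvariants of $W$ form a free module of rank one, and (\ref{kos}) shows that $u=0$ there. So the Selmer group at $x$ with no condition at $\ell$ has a subspace of dimension at least $h_W(D')$ on which $u=0$ in the coinvariants. By reciprocity with $b$, every class in this Selmer group is unramified at $\ell$. Thus it is the original Selmer group. The subspace does not contain $c$, so $h_W(D')<h_W(D)$.
\end{proof}

\begin{lemma}\label{supp}
If $L_Q$ vanishes on a prime divisor $D$, then $h_V(D)>0$.
\end{lemma}

\begin{proof}
Among all counterexamples $(Q,D)$, choose one with $\sum_{W\in\cW}h_W(D)$ minimal. By lemma \ref{vert} and (\ref{norm}), $D$ has characteristic zero and no $X_\ell$ vanishes on it. By proposition \ref{key}, some $h_W(D)$ is positive.

Apply lemma \ref{dich} to $W$, and let $D'\supset D$ be a component of $L_{Q\ell}=0$. By minimality no $h_{W'}$ drops, so $D'$ contains $Y$. Since $L_{Q\ell}$ is not a unit at $Y$, the module $W$ is of the first kind. Hence $h_{W'}(D')\le1$ for $W'$ of the first kind, and $h_{W'}(D')=0$ for the second kind. Also $D'$ is not special: the level sets of $\Psi(\Frob_q)$ in $\cX_Q$ are smooth in characteristic zero, while $D$ and $Y$ meet at $x$.

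Replace $(Q,D)$ by $(Q\ell,D')$. All four lists are now available. So there are distinct modules $W_1,W_2$ of the first kind with $h_{W_1}(D)=h_{W_2}(D)=1$. Label them so that
\begin{equation}\label{label}
\ord_DC_Q(W_1)\ge\ord_DC_Q(W_2).
\end{equation}
We apply lemma \ref{dich} to $W_1$, with a more careful choice of $\sigma$. Let $c_1,b_1,b_2$ be nonzero Selmer classes at $x$ for $W_1$, $W_1^*(1)$ and $W_2^*(1)$.

As a $\QQ_p[\bG]$-module, $W_2^*(1)_x$ has no constituent in common with the other two. For $W_1$, this is because $\iota$ acts by the distinct scalars $\alpha^{\pm j}\in\QQ_p$. For $W_1^*(1)$, note that both modules are isotypic and differ by a nontrivial twist $\epsilon^i\chi$. Determinants over $\QQ_p$ detect $i$, and inertia at $d$ and $d'$ detects $\chi$. Hence the image of $\bH$ under $(c_1,b_1,b_2)$ is open in the product of its images under $(c_1,b_1)$ and under $b_2$.

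Modulo the $\QQ_p$-span of $b_2(\bH)$, the cocycle $b_2$ is inflated from $\bG/\bH$, and so is a coboundary. We may therefore assume that it takes values in that span. Replace $\sigma$ by $\sigma^{p^a}$ for large $a$. This does not change the divisor $e=0$ near $x$, and it puts $b_2(\sigma)$ in $b_2(\bH)$. We can then multiply $\sigma$ by an element of $\bH$ so that $b_2(\sigma)=0$, while $c_1(\sigma)$ and $b_1(\sigma)$ are nonzero in the coinvariants.

Adjoin $\ell$, put $C_i=C_{Q\ell}(W_i)$, and work in the local ring of $\cX_{Q\ell}$ at $x$, with maximal ideal $\mathfrak n$. With no condition at $\ell$, the Selmer group of $W_1$ at $x$ is spanned by $c_1$. By (\ref{kos}), $c_1$ does not lift to $\kappa[X_\ell]/(X_\ell^2)$. Hence $C_1\notin\mathfrak n^2$. On the other hand, $b_2$ is trivial at $\ell$, so the Selmer group of $W_2$ with no condition at $\ell$ has dimension two. Hence $C_2\in\mathfrak n^2$.

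By minimality, $C_1$ and $C_2$ both vanish on a component $D'\supset D$ of $L_{Q\ell}=0$. Therefore $C_2\in C_1\mathfrak n$. Putting $X_\ell=0$ and using (\ref{norm}), we get $\ord_DC_Q(W_2)>\ord_DC_Q(W_1)$. This contradicts (\ref{label}).
\end{proof}

\begin{prop}\label{large}
If $k\ge k_0$, then $L_\emptyset\sim C_\emptyset(V)$ in $\Lambda$.
\end{prop}

\begin{proof}
We show that $L_Q$ and $C_Q(V)$ have the same order along every prime divisor $D$, for all $Q$ as in lemma \ref{vert}. We use induction on $h_V(D)$. If $h_V(D)=0$, both orders are zero by lemma \ref{supp}.

Otherwise, apply lemma \ref{dich} with $W=V$, and let $D'\supset D$ be a prime divisor of $\cX_{Q\ell}$. If $h_V(D')<h_V(D)$, the orders along $D'$ agree by induction. If $D'$ contains $Y$, then $L_{Q\ell}$ and $C_{Q\ell}(V)$ are both regular parameters at $Y$. By lemma \ref{supp} they define the same divisor there, so the orders along $D'$ agree again. Thus $L_{Q\ell}/C_{Q\ell}(V)$ is a unit in the local ring of $\cX_{Q\ell}$ at $D$. Putting $X_\ell=0$ completes the induction.

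So $L_Q\sim C_Q(V)$. Now put all $X_\ell=0$. Each $E_\ell(V)$ becomes a nonzero constant $(1-\alpha^j)(1-\alpha^{-j})$, and (\ref{norm}) gives the result.
\end{proof}

\section{Eisenstein series on unitary groups}

We begin the proof of proposition \ref{key}. From now on $\Sigma$ is the set of primes dividing $2Mrd$, and $S$ is its union with the $\ell_N$. Fix a general point $x:R_Q\to A$ of $D$. If $D$ is special at $q_0\in\Sigma$, embed $A$ in $\Zb$ so that the stated inequality holds.

Let $p^e$ be the power of $p$ in the level of $f$. Let $R_N$ be the reduced, finite flat quotient of $R_Q$ whose points are those where $\psi$ is a Dirichlet character of conductor $p^s\prod\ell_N$ with $e<s\le N$. The kernel of $R_Q\to R_N$ tends to zero. So $x$ induces maps $R_N\to A/\ga^{j_N}$ with $j_N\to\infty$. We regard Dirichlet characters as idele class characters, with value $\psi(v)$ on a uniformizer at a good prime $v$.

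\medskip
{\bf (a) Modular forms.} Let $G_m$ be the unitary group over $K$ of the matrix $w_m=\left(\begin{smallmatrix}0&-1_m\\1_m&0\end{smallmatrix}\right)$. Its Siegel parabolic $P_m$ is generated by the elements $\bm(a)=\diag(a,a^{*-1})$ and $u(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$. A form of weight $k$ is a function $F(z,g)$, holomorphic in the Hermitian half-space and smooth on $G_m(\AA_f)$, such that $F(\gamma z,\gamma g)=j(\gamma,z)^kF(z,g)$ for $\gamma\in G_m(\QQ)$. Here $j(\gamma,z)=\det(cz+d)$. It has an expansion
\[
F(z,g)=\sum_{T\ge0}a(T,g)\,e^{2\pi i\tr Tz}.
\]
Our forms are fixed by $u(X)$ for $X$ integral at $p$.

Call $g$ {\em ordinary} if $g_p\in P_m(\ZZ_p)$. The expansions at such $g$ are those at the cusps of the Igusa tower. A form over $R_N$ is a family of forms indexed by the points of $R_N$. It is {\em integral} if $a(T,g)\in R_N\otimes_\cO\Zb$ for all ordinary $g$. By the $q$-expansion principle, it suffices to check this for ordinary $g=\bm(a)$. Congruences always refer to these coefficients.

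Put $\cO_p=\cO_K\otimes\ZZ_p$. For $b\in\cO_p\cap K_p^\times$, let $U_bF$ be $\bar b^{\,mk}$ times the average of $u(X)\bm(b1_m)F$ over integral $X$. Here $\bar b$ is mapped to $\QQ_p$ by the fixed embedding. These operators preserve integrality.

We use the following standard fact.

\begin{lemma}\label{lift}
Let $B$ be a finite quotient of $R_N$, and let $F$ be an integral form whose coefficients for singular $T$ vanish in $B\otimes\Zb$. Then the image of $F$ is a $B$-linear combination of integral cusp forms of some weight $k'$. One can take $k'$ arbitrarily large and $k'-k$ divisible by $(p-1)p^a$ for any given $a$. This is compatible with the $U_b$ and with the Hecke operators away from $p$.
\end{lemma}

\begin{proof}
Take a neat level. On the minimal compactification, the Igusa coverings of the ordinary locus are affine, and the sheaf of cusp forms commutes with base change (\cite[\S3]{Hi}, \cite[\S8.2]{Lan}; compare \cite[\S6.1]{HLTT}). So $F$ lifts to a $p$-adic cusp form. In the normalized model of the given $p$-level, the Igusa covering is open and closed in the locus where the Hasse invariant is invertible. Extend by zero, multiply by a high power of the Hasse invariant, and lift by ampleness.
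\end{proof}

{\bf (b) The functional attached to $f$.} Choose a character $\tau_0$ of $\AA_{K,f}^\times$ with $\tau_0(y)=\bar y^{-k}$ on $K^\times$ and $\tau_0|_{\AA_f^\times}=\nu^{-1}|\cdot|^k$. We take it to be unramified except at one place $\bar{\mathfrak q}$ above each $q\mid Mp$. Put
\[
\tau=\tau_0\cdot(\nu\psi)\circ N_{K/\QQ},\qquad \tau'=\tau|_{\AA_f^\times}=\nu\psi^2|\cdot|^k .
\]
A hat denotes the $p$-adic avatar, so that $\hat\tau(b)=\tau(b)\bar b^k$ for $b\in K_p^\times$.

The form $f$ extends to a form on $G_1$ whose expansion at $\bm(a)$ is $\tau_0(a)\sum_{y>0}a_{ya\bar a}\,e^{2\pi iyw}$. Let $\pi$ be the representation which it generates. Its tame level $\cK$ is the usual group $K_1(M)$ at the primes $\mathfrak q\mid M$, and is maximal elsewhere. Suppose that $F$ has tame level $\cK$ and that $\bm(\cO_p^\times)$ acts on it by $\tau_0$. Then $F$ is a collection of classical forms
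\[
F_a(w)=\tau_0(a)^{-1}F(N(a)w,\bm(a))
\]
on $\Gamma_1(M)\cap\Gamma_0(p^s)$, indexed by the ideal classes of $K$. Here $N(a)$ is the norm of the ideal of $a$.

In the ordinary Hecke algebra of weight $k$ and tame level $M$, let $t_f=c_fe_f$ be a minimal integral multiple of the idempotent of $f$. Put
\[
\lambda_f(h)=a_1(t_fh),\qquad \lambda(F)=\sum_a\lambda_f(F_a).
\]
The functional $\lambda_f$ is integral and nonzero modulo $\varpi$. By Hida theory its reduction is defined on forms modulo $p$ on the ordinary locus, and it lies in a finite set independent of $k$. The functional $\lambda$ is a Hecke eigenfunctional, and
\begin{equation}\label{lamU}
\lambda\circ U_b=\hat\tau_0(b)\,a_p^{\ord_p(b\bar b)}\,\lambda .
\end{equation}

{\bf (c) Siegel Eisenstein series.} Let $I_m(\tau)$ be the space of smooth functions on $G_m(\AA_f)$ with $\phi(\bm(a)u(X)g)=\tau(\det a)\phi(g)$. For $k>2m$, and for $\phi$ equal to the normalized spherical vector outside $S\cup\{p\}$, put
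\[
\bE_m(z,g;\phi)=\prod_{i=0}^{m-1}\frac{\Gamma(k-i)\,L^{S}(\tau'\chi_K^i,-i)}{(2\pi i)^{k-i}}\sum_{\gamma\in P_m(\QQ)\backslash G_m(\QQ)}j(\gamma,z)^{-k}\phi(\gamma g).
\]
Let $W_T(\phi_v)$ be the Fourier transform at $T$ of $X\mapsto\phi_v(w_mu(X))$. It determines $\phi_v$, and
\begin{equation}\label{Wm}
W_T(\bm(a)\phi_v)=\tau(\det\bar a)^{-1}|\det a|_K^m\,W_{a^*Ta}(\phi_v).
\end{equation}
For $T>0$, Shimura's formula \cite[13.6, 18.14, 19.2]{Sh} gives, up to a $p$-adic unit depending only on $m$, $k$ and $K$,
\begin{equation}\label{four}
a(T,1)=(\det T)^{k-m}\prod_{v\in S\cup\{p\}}W_T(\phi_v)\prod_{v\notin S\cup\{p\}}f_{T,v}(\tau'(v)).
\end{equation}
Here $f_{T,v}\in\ZZ[X]$ is $0$ if $T$ is not integral at $v$, and is $1$ if $T$ is unimodular at $v$. If some $\phi_v$ is supported in the big cell, then the coefficients for singular $T$ vanish at all $\bm(a)$.

At $p$ the character $\tau'$ is ramified, of conductor $p^s$. Let $\phi^{ord}$ be supported on $P_m\cdot\left(\begin{smallmatrix}1&0\\p^sM_m(\ZZ_p)&1\end{smallmatrix}\right)$ and equal to $1$ on those lower unipotent matrices. Using the Smith normal form of $X$, one sees that $\phi^{ord}(w_mu(X))$ is, up to sign, the convolution of the distribution $\tau'(\det X)^{-1}$ with the characteristic function of $M_m(\ZZ_p)$. By the Godement--Jacquet functional equation, $W_T(\phi^{ord})$ is a nonzero constant times $\tau'(\det T)|\det T|^{-m}$ for integral $T$, and is $0$ otherwise. Translating by $P_m(\QQ_p)$, we obtain for each Schwartz function $\Xi$ a section $\phi_\Xi$ with
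\[
W_T(\phi_\Xi)=\tau'_p(\det T)\,|\det T|_p^{-m}\,\Xi(T).
\]
The product of $(\det T)^{k-m}$ with the first two factors is a unit of $R_N$.

For $v\in S$ we define a lattice $\cI_{m,v}$ of sections.
\begin{itemize}
\item For $v=\ell_N$, take all sections with values in $R_N\otimes\Zb$.
\item For $v\in\Sigma$, the family $\tau_v$ is a fixed character times an unramified one with parameter $Y_v=\psi(v)$. Take all sections with values in $\cO[Y_v^{\pm1}]$.
\item There is one exception, when $v=q_0$ and $\tau'$ is unramified at $q_0$. Then $I_m(\tau_v)$ is a twist of an unramified representation, with twisted spherical vector $\phi^0$. Take the $\cO[Y_v^{\pm1}]$-span of the translates of $b_m\phi^0$, where $b_m=\prod_{i<m}L_v(\tau',-i)$.
\end{itemize}
In the exceptional case $W_T(b_m\phi^0)=\pm f_{T,v}$. So in every case $\cI_{m,v}\otimes\Zb$ contains a section with $W_T=\Phi(T)$, for any $\Zb$-valued Schwartz function $\Phi$ supported on invertible $T$.

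Each lattice is spanned by translates of sections supported in the big cell, or of $b_m\phi^0$. Hence (\ref{Wm}) and (\ref{four}) show that $\bE_m$ is integral whenever the $\phi_v$ lie in these lattices and $\phi_p=\phi_\Xi$, with $\Xi$ valued in $R_N\otimes\Zb$ and supported on integral matrices.

\medskip
{\bf (d) Pullback.} Embed $G_n\times G_1$ in $G_{n+1}$, and write Hermitian matrices of size $n+1$ as $\left(\begin{smallmatrix}T&y\\y^*&T_0\end{smallmatrix}\right)$. Let $\xi$ be a Schwartz function on $\cO_p^n$, with values in $R_N\otimes\Zb$, such that $\xi(yb)=(\tau_0/\tau)(b)\,\xi(y)$ for $b\in\cO_p^\times$. Let $\Xi$ be $\xi(y)$ if $T$ and $T_0$ are integral, and $0$ otherwise. Let $\phi\in\bigotimes_{v\in S}\cI_{n+1,v}$ be fixed by $1\times\cK$. Restrict $\bE_{n+1}(\phi\otimes\phi_\Xi)$ to $G_n\times G_1$ and apply $\lambda$ in the second variable. The result is an integral form $\cE_n(\phi,\xi)$ on $G_n$.

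\begin{prop}\label{klingen}
Suppose that $k>2n+2$.

(i) Outside $S\cup\{p\}$, the form $\cE_n(\phi,\xi)$ has the Hecke eigenvalues of the unnormalized induction of $(\tau\circ\det)\otimes\pi$ from the Levi subgroup $GL_{n-1}\times G_1$. It is an eigenform for $U_b$, with eigenvalue $\hat\tau(b)^{n-1}\hat\tau_0(b)\,a_p^{\ord_p(b\bar b)}$.

(ii) Let $n\ge2$. Each coefficient of $\cE_n(\phi,\xi)$ at a singular $T$ and an ordinary $g$ is an integral multiple of an ordinary coefficient of some $\cE_{n-1}(\phi',\xi')$. Here $\phi'$ is the restriction of a translate of $\phi$ by $\prod_{v\in S}G_n(\ZZ_v)$, renormalized by $b_n/b_{n+1}$ in the exceptional case.
\end{prop}

\begin{proof}
The first assertion is the pullback formula \cite[\S22]{Sh}, since $\lambda$ is a Petersson product with a cusp form. By (\ref{Wm}), the operator $U_b$ in the first variable replaces $\xi(y)$ by $\hat\tau(b)^n\xi(\bar by)$. The operator $U_{\bar b}$ in the second variable replaces it by $\hat\tau(\bar b)\xi(\bar by)$. Now use (\ref{lamU}) and the invariance of $\tau/\tau_0$ under conjugation.

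For (ii), a change of basis over $\cO_{K,(p)}$ reduces us to $T=\diag(0,T')$. The Iwasawa decomposition then reduces us to the Siegel $\Phi$-operator applied to a translate by the maximal compact subgroup. On a convergent Eisenstein series, this operator restricts the section from $G_{n+1}$ to $G_n$. The restriction of $\phi_\Xi$ is a fixed multiple of $\phi_{\Xi'}$, where $\Xi'(T')=\Xi(\diag(0,T'))$. This is clear for the translates $u(X)\phi^{ord}$, and they span the sections in question.

So the $\Phi$-operator sends $\bE_{n+1}(\phi,\xi)$ to $\beta\,\bE_n(\phi',\xi')$, with $\beta$ independent of $\phi$ and $\xi$. Every pair $(\phi',\xi')$ occurs, and by (\ref{four}) some $\bE_n(\phi',\xi')$ has a unit coefficient. Hence $\beta$ is integral. Now apply $\lambda$.
\end{proof}

\begin{prop}\label{bottom}
There are polynomials $\cP_v(Y_v)$ over $\cO$, for $v\in\Sigma$, independent of $N$ and nonzero at $x$, such that every $\big(\prod\cP_v\big)\cE_1(\phi,\xi)$ is $L_{Q,N}$ times an integral form.
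\end{prop}

\begin{proof}
Since $\tau/\tau_0$ is ramified at both places above $p$, the function $\xi$ is a finite combination of dilates of the function $\xi_0$ which equals $\tau_0/\tau$ on $\cO_p^\times$ and $0$ elsewhere. By (\ref{lamU}), dilation multiplies $\cE_1$ by a unit. So we may take $\xi=\xi_0$.

Fix a point $\psi$ of $R_N$, of $p$-conductor $p^s$. Using (\ref{lamU}) with $b=p^s$, replace $\xi_0(y)$ by $\xi_0(p^sy)$. On the new support, the determinant lies in $-y\bar y(1+p^{2s}\ZZ_p)$. So $W_T(\phi_p)$ is now a Schwartz function, and $\phi_p$ is supported in the big cell. By Fourier inversion, $\phi_p(w_2u(X))$ is supported on the integral $X$ with $X_{12}\in\cO_p^\times$. Including the factor from (\ref{lamU}), its value there is $c(\psi)\,\psi_p(X_{12}\bar X_{12})^{-1}$, where
\[
c(\psi)=\pm\big(a_p^{-s}\,p^{s(k-2)}\,\psi_p(p)^{-s}\,G(\psi_p)\big)^2 .
\]

Let $\delta\in G_2(\ZZ)$ have bottom rows $\left(\begin{smallmatrix}1&1&0&0\\0&0&1&-1\end{smallmatrix}\right)$. The group $G_1\times G_1$ has two orbits on $P_2\backslash G_2$, and $\delta$ represents the open one. The section $\phi_p$ vanishes on the closed one. So, up to its normalizing factor and a sign, the pullback is
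\[
\sum_{\gamma\in G_1(\QQ)}(z+\gamma w)^{-k}j(\gamma,w)^{-k}\,\phi\big(\delta(g,\gamma h)\big).
\]
For $v\neq p$, let $\phi_v^\flat$ be supported on $P_2\delta(1,\cK_v)$ and equal to $1$ on $\delta(1,\cK_v)$. On the open orbit,
\begin{equation}\label{doub}
\phi_v=\sum_{g\in\cK_v\backslash G_1(\QQ_v)}\phi_v\big(\delta(g,1)\big)\cdot(g^{-1},1)\phi_v^\flat .
\end{equation}
Let $F^\flat$ be the result of applying $\lambda$ to the unnormalized pullback, with $\phi_v^\flat$ at all $v\ne p$. Then $\cE_1$ is obtained from $F^\flat$ by the sums (\ref{doub}). These are the local doubling integrals \cite{LR}. There are three cases.
\begin{itemize}
\item For $v\notin S\cup\{p\}$, the sum, together with the local normalizing factor, multiplies $F^\flat$ by the Euler factor at $v$ of $L(f\otimes\psi,k-1)L(f\otimes\psi\chi_K,k-1)$.
\item For $v=\ell_N$, the space $I_1(\tau_v)$ has no $\cK_v$-fixed vector. So $\phi_v$ vanishes on the closed orbit, and the sum is finite with integral coefficients.
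\item For $v\in\Sigma$, the sum is a Laurent series in $Y_v$ with integral coefficients. It is a rational function with a denominator $\cP_v$ independent of $\phi_v$, and we take $\cP_v$ prime to $\varpi$. If $v\ne q_0$, then $\cP_v$ is nonzero at the general point $x$. At $q_0$ we have $\tau'=\epsilon^{-3}\det V$, so $|\tau'_x(q_0)|\le q_0^{-2}$. In that range $b_2$ is regular, and the integral converges because $\pi$ is tempered. So there is no pole at $x$.
\end{itemize}

It remains to compute $F^\flat$. We do this on the identity component; the other components are treated in the same way. There the kernel is
\[
\pm\,c(\psi)\sum_{\gamma\in\Gamma_1(M),\ p\,\nmid\, c}\nu_p(c)^{-1}(z+\gamma w)^{-k}j(\gamma,w)^{-k},
\]
where $c$ is the lower left entry of $\gamma$. On $\Gamma_1(M)\cap\Gamma_0(p^e)$, put
\[
(h,h')=\int h\,\overline{h'}\,(w-\bar w)^{k-2}\,dw\wedge d\bar w .
\]
Let $(f|W)(w)=(Mp^e)^{-1}w^{-k}f(-1/Mp^ew)$, and let $f'(w)=\overline{(f|W)(-\bar w)}$. Then $\lambda_f(h)=c_f\,(h,f')/(f,f')$.

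The sum of $(z+\gamma w)^{-k}j(\gamma,w)^{-k}$ over a congruence subgroup is $2\pi i/(k-1)$ times the reproducing kernel, up to a sign and a power of $2$. The $\gamma$ with $p\nmid c$ form $p^e$ cosets. The sum of the corresponding translates of $f|W$ is a prime-to-$p$ translate of $U_p^ef=a_p^ef$. Therefore $F^\flat$ is
\[
c(\psi)\cdot\frac{2\pi i}{k-1}\cdot\frac{c_f}{(f,f')}
\]
times an integral form independent of $\psi$.

Multiply by the Euler product and by $\Gamma(k)\Gamma(k-1)/(2\pi i)^{2k-1}$, and compare with (\ref{interp}). The Gauss sums at the $\ell_N$ and at $d$ are units of $R_N\otimes\Zb$. We obtain $L_{Q,N}$, times the analogous integral element for $\psi\chi_K$, times Euler factors at $\Sigma$, times
\[
c_f\,\Omega^+\Omega^-/(f,f').
\]
This last number is integral. Indeed, let $\delta^\pm$ be the primitive eigensymbols of $f$, and let $[\ ,\ ]$ be the cup product twisted by $W$. Then $(f,f')\sim\Omega^+\Omega^-[\delta^+,\delta^-]$. The pairing is perfect on the symbols localized at the maximal ideal of $f$. For, by Hida's control theorem, it reduces modulo $\varpi$ to Poincar\'e duality with coefficients of rank one. Choose $\delta$ of sign $+$ with $[\delta,\delta^-]=1$. Then $t_f\delta=c_f[\delta^+,\delta^-]^{-1}\delta^+$ is integral.
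\end{proof}

\section{Eisenstein series modulo $p$}

\begin{prop}\label{modp}
There are an integer $n_0$ and a field $F_0$, depending only on $M,p,\FF,r,K$, with the following property. If $k>2n_0+2$, then for every $Q$ and $N$ some $\cE_n(\phi,\xi)$ with $n\le n_0$ is nonzero modulo the maximal ideal. The $\Sigma$-component of $\phi$ can be taken in a finite set independent of $N$.
\end{prop}

\begin{proof}
Let $\tau_1$ be a character of $\AA_{K,f}^\times$, unramified outside $d$, with $\tau_1(y)=\bar y^{-1}$ on $K^\times$ and $\tau_1|_{\AA_f^\times}=\chi_K|\cdot|$. A Schwartz function $\Phi$ on $\AA_{K,f}$ gives a theta series of weight one on $G_1$:
\[
\theta_\Phi(w,\bm(a))=\tau_1(a)\sum_{y\in K}\Phi(ya)\,e^{2\pi iy\bar yw}.
\]
Take $\Phi_1,\dots,\Phi_n$ equal to the characteristic function of the integers outside $S$, except that $\Phi_n=\xi_0$ at $p$. Let $\xi$ be the product of their $p$-components. Let $\Phi_0$ be a Schwartz function on $\QQ_S^\times$. Choose $\phi$ so that its Fourier transform at $\left(\begin{smallmatrix}T&y\\y^*&T_0\end{smallmatrix}\right)$ is supported near $T=1_n$, and equals $\Phi_0(T_0-y^*y)\prod\Phi_i(y_i)$ for $T=1_n$.

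Splitting off the unimodular block $1_n$ reduces the polynomials $f_{T,v}$ to those of rank one (see \cite{Ik}). So, by (\ref{four}), the coefficient at $T=1_n$ of the pullback is a unit times
\begin{equation}\label{FJ}
\theta_{\Phi_1}\cdots\theta_{\Phi_n}\cdot E .
\end{equation}
Here $E$ is the Eisenstein series on $G_1$ of weight $k-n$ and character $\tau\tau_1^{-n}$, with Fourier transform $\Phi_0$ at $S$ and the ordinary section at $p$. The map from $\phi$ to this coefficient commutes with $G_1(\QQ_S)$.

We now work modulo the maximal ideal. Let $n_1$ be a multiple of $p-1$ and of the order of the reduction of $\hat\tau_1$, and take $n\equiv1\pmod{n_1}$. Then the reduction of $E$ does not depend on $n$. The reductions of $\hat\tau$, $\xi_0$ and $\lambda_f$ lie in finite sets, so we may treat each possibility separately. Write $\theta=\theta_{\Phi_n}$.

\medskip
{\em Step 1: the prime $r$.} Suppose first that $Q$ is empty. We have $G_1(\QQ_r)=GL_2(\QQ_r)$. Write the elements of $1+rM_2(\ZZ_r)$ as $1+r\left(\begin{smallmatrix}*&b\\c&*\end{smallmatrix}\right)$.

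Take $\Phi_0$ to be the characteristic function of $r^{-2}(1+r\ZZ_r)$ at $r$, and of the units at the other primes of $\Sigma$. Then this group acts on $E$ by $\zeta^b$, for a primitive $r$-th root of unity $\zeta$. The coefficient of $E$ at $r^{-2}$ is a unit.

The Weil representation at $r$ is an unramified twist of the linear action on functions on $\QQ_r^2$. On the function $\zeta^{y_1/r}$, supported on $r\ZZ_r\times(1+r\ZZ_r)$, the group acts by $\zeta^c$. Take this for $\Phi_n$ at $r$. Choose $\Phi_n$ at $2$ so that some vector is the only one of its norm in the support. Then $h_0=\theta E$ is a nonzero cusp form modulo $p$, and the group acts on it by $\zeta^{b+c}$.

By lemma \ref{lift}, each Hecke eigensystem in the finite module generated by $h_0$ lifts to a cusp form with the same action at $r$. The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ has eigenvalues $\pm1$. So the local component at $r$ is a principal series whose two characters send $1+r$ to $\zeta$ and $\zeta^{-1}$ \cite[\S14]{BH}. Thus $\sigma_r$ has trace $\zeta+\zeta^{-1}\ne2$ in the residual Galois representation.

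Let $F_0$ contain the fields cut out by these finitely many representations and the fields listed in section 2. Let it also contain the ray class field of $K$ of conductor $r(2Mdp)^a$, for $a$ large. If $\ell$ is an auxiliary prime, then $T_\ell-2$ is injective on the Hecke module generated by $h_0$. Here and below we write $\ell$ for $\ell_N$. Moreover $\ell\equiv1\pmod p$, the centre of $GL_2(\QQ_\ell)$ fixes $\theta$ and $E$, and $T_\ell$ acts on both by $2$.

\medskip
{\em Step 2: the primes of $Q$.} At $\ell$, let $\Phi_0$ be $\psi_\ell$ on $\ZZ_\ell^\times$ and $0$ elsewhere. Let $\Phi_n$ be the characteristic function of $\mathfrak l^2$, where $\mathfrak l\mid\ell$, and let the other $\Phi_i$ be unramified. By (\ref{Wm}), $\phi_\ell$ is fixed by the diagonal torus of $\cK_\ell$. Average it over the pro-$\ell$ radical of $K_0(\ell^2)$, and then sum over $\cK_\ell/K_0(\ell^2)$.

We compute the effect on $\theta E$. View $\theta$ and $E$ as functions on the tree of $GL_2(\QQ_\ell)$, with base vertex $z_0$. The new theta series is $\theta(z_2)$, and the new Eisenstein series is $E(z_0)-2E(z_1)+E(z_2)$, for a path $z_0,z_1,z_2$. We must sum their product over all paths of length two from $z_0$. Since $\ell+1=2$, the three terms give
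\[
2h_0-2(2T_\ell-2)h_0+(T_\ell^2-2)h_0=(T_\ell-2)^2h_0 .
\]
Doing this for every $\ell\in Q$ replaces $\theta E$ by $h=\prod_\ell(T_\ell-2)^2h_0$. This form is nonzero, and it lies in a finite set independent of $Q$ and $N$.

\medskip
{\em Step 3: the remaining theta series.} The $\theta_\Phi$ are restrictions of theta constants of genus two along $G_1\subset Sp_4$. Mumford \cite[\S6]{Mu} proved that the theta constants of level $\delta$, with $8\mid\delta$, give an immersion over $\ZZ[1/\delta]$ of the moduli scheme of abelian surfaces with symmetric theta structure.

Take $\delta$ to be a high power of $\prod_{v\in\Sigma}v$. Let $\cK'\subset\cK$ be the corresponding level. It is pro-$v$ at each $v\in\Sigma$ and fixes $h$. For large $\delta$, the action of $\cO_K$ on a polarized surface is determined by its action on the $\delta$-torsion. So the reductions of the $\theta_\Phi$ of level $\cK'$ give an immersion of the open curve of level $\cK'$ over $\overline\FF_p$.

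Let $B$ be the affine ring of the compactified curve minus its supersingular points. Divide the products of $an_1$ theta series, for $a\geq0$, by the appropriate power of the Hasse invariant. They span a subring $B'\subset B$. It has the same total ring of fractions as $B$. It also contains a function with a pole at every supersingular point, so $B$ is finite over $B'$. Hence the products of positive degree span a space containing an ideal $\mathfrak b\subset B$ of finite colength.

Take a component on which $h\ne0$. Cusp forms modulo $p$ on it are differentials on the Igusa covering, and $U_p$ is the Cartier operator. On a smooth affine curve, a high power of the Cartier operator maps any nonzero submodule of differentials onto all of them. Thus a high power of $U_p$ maps $\mathfrak bh$ onto all cusp forms on that component. The trace from level $\cK'$ to level $\cK$ is surjective on differentials. Since $\lambda_f\neq0$ and $\lambda_f\circ U_p=a_p\lambda_f$, the composite of $\lambda$ with the trace is nonzero on $\mathfrak bh$.

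So it is nonzero on $\theta_{\Phi_1}\cdots\theta_{\Phi_{n-1}}h$ for some $n$ and some $\Phi_i$. These depend only on $h$ and on the reduction of $\lambda_f$. Average the section in (\ref{FJ}) over $\cK'$ and sum it over $\cK/\cK'$. The resulting $\cE_n(\phi,\xi)$ has a unit coefficient at $T=1_n$.
\end{proof}

\section{Cusp forms and Selmer groups}

Let $\Pi$ be a cuspidal representation of $G_n$ generated by a holomorphic form of weight $k'>4n$. It has a Galois representation $R_\Pi$ of $G_K$, of dimension $2n$. This is de Rham and is compatible with the local Langlands correspondence at every split prime, including $p$ \cite[Theorem 2.3.3]{ACC}. We normalize it as follows. If $\Pi_v$ is a constituent of the unnormalized principal series with characters $\tau_1,\dots,\tau_n$, then the semisimplified parameter is
\begin{equation}\label{param}
\bigoplus_{i=1}^n\ \tau_i\,\epsilon^{1-i}\ \oplus\ (\tau_i^c)^{-1}\epsilon^{i-2n}.
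\end{equation}

\begin{lemma}\label{ordlem}
Suppose that $\Pi$ contains an eigenvector of the $U_b$ with unit eigenvalues $\mathbf u(b)$. Then, at each $v\mid p$, there is a $G_{K_v}$-stable subspace $F_v^+\subset R_\Pi$ of dimension $n$ such that $F_v^-=R_\Pi/F_v^+$ has determinant $\mathbf u\,\epsilon^{-n(n-1)/2}$. No nonzero $G_K$-stable subspace lies in both spaces $F_v^+$.
\end{lemma}

\begin{proof}
The eigenvalue $\mathbf u$ is a central exponent of the Jacquet module for $P_n$. So the semisimplified parameter at $v$ is a sum of two pieces of dimension $n$, one of which has the stated determinant. Since $\mathbf u$ is a unit, the Newton and Hodge polygons meet at their midpoints. Weak admissibility gives $F_v^+$ (compare \cite[Theorem 3.1.2]{CN}). The two pieces have no common slope. By the geometric lemma, the $U_b$ therefore act by scalars on the part of $\Pi_p$ where they have unit eigenvalues.

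Give $\epsilon$ Hodge--Tate weight $1$. The weights of $F_v^+$ are at least $k'+1-2n$ at one place and at least $1-2n$ at the other. So the determinant of a subspace as in the statement is an algebraic Hecke character whose Frobenius values have absolute value greater than $1$. But $\Pi$ is unitary, so in the normalization (\ref{param}) all Frobenius eigenvalues at good split primes have absolute value at most $1$.
\end{proof}

By proposition \ref{klingen}, the Hecke eigenvalues of $\cE_n$ are those of $\mu\otimes\Theta$, where
\[
\mu=\hat\tau\,\epsilon^{2-n}(\det V)^{-1},\qquad \Theta=\bigoplus_{i=0}^{n-2}\epsilon^{-i}\ \oplus\ V\ \oplus\ \bigoplus_{i=0}^{n-2}(\det V)(i).
\]
Its $U_b$-eigenvalue gives, through lemma \ref{ordlem}, the determinant of $\mu\otimes\Theta^-$, where
\[
\Theta^-=V/V^+\ \oplus\ \bigoplus_{i=0}^{n-2}(\det V)(i).
\]

A sequence of integral forms, one over each $R_N$, is {\em negligible} if its ordinary coefficients tend uniformly to zero under $x$. A {\em datum} is a sequence $(\phi_N,\xi_N)$ as in section 4(d) whose $\Sigma$-component is a pure tensor independent of $N$.

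The next lemma controls ramification at $q_0$. Let $\Pi_0$ be the irreducible representation of $G_n(\QQ_{q_0})=GL_{2n}(\QQ_{q_0})$ whose Weil--Deligne parameter is that of $(\mu\otimes\Theta)_x$. By the theory of Schneider and Zink \cite[Proposition 6.5.3]{BC}, $\Pi_0$ contains an irreducible representation $\varsigma$ of $GL_{2n}(\ZZ_{q_0})$ with the following property. Any irreducible representation containing $\varsigma$ has the same inertial type as $\Pi_0$, and its monodromy is dominated by that of $\Pi_0$.

\begin{lemma}\label{type}
Suppose that $D$ is special at $q_0$ and that $n\geq2$. If some datum gives a non-negligible sequence $\cE_n$, then so does a datum which is $\varsigma$-isotypic at $q_0$.
\end{lemma}

\begin{proof}
Fix the datum away from $q_0$. Consider sequences of expansions modulo negligible sequences, and tensor with $\kappa$. This is a representation of $G_n(\QQ_{q_0})$. Extend $\lambda$ to all levels at $q_0$ by averaging, which introduces only bounded denominators. Then the forms $\cE_n$ span a nonzero quotient of
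\[
Z=\big(\cI_{n+1,q_0}\otimes_x\kappa\otimes\pi_{q_0}^\vee\big)_{G_1(\QQ_{q_0})}.
\]
It suffices to show that every irreducible quotient of $Z$ is $\Pi_0$.

In normalized notation, $I_{n+1}(\tau_x)=\chi_1\times\chi_2$, where the $\chi_i$ are characters of $GL_{n+1}$ with opposite real exponents. Relabel them so that $\chi_1$ has exponent $\ge0$. Then $\cI_{n+1,q_0}\otimes_x\kappa\cong\chi_1\times\chi_2$. If $\tau'$ is ramified at $q_0$, this holds because both orders give the same irreducible representation. If $\tau'$ is unramified, then $\chi_1\times\chi_2$ is generated by the twisted spherical vector \cite{Ze}. By Nakayama's lemma the same holds for the family near $x$, and $\cI_{n+1,q_0}$ is this cyclic module.

Filter $\chi_1\times\chi_2$ by the two orbits of $G_n\times G_1$. The closed orbit gives a principal series of $G_1$ with exponent at least $n/2\geq1$. It has no tempered constituent, so it does not contribute to $Z$. The open orbit shows that $Z$ is a quotient of $\chi_1'\times\pi_{q_0}\times\chi_2'$, where $\chi_i'$ is the corresponding character of $GL_{n-1}$.

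Each of the three products of two factors, taken in this order, has a unique irreducible quotient, whose parameter is the sum of the two parameters. For $\chi_1'\times\chi_2'$ this is in \cite{Ze}. A product involving $\pi_{q_0}$ is irreducible unless two segments are juxtaposed \cite{BLM}. If they are, the signs of the exponents make it a quotient of a standard module. Gurevich and M\'{\i}nguez \cite{GM} prove that this property passes from the pairs to the whole product, provided that all but two of the factors have irreducible squares. That holds here. So the unique irreducible quotient is $\Pi_0$.
\end{proof}

\begin{prop}\label{descent}
Let $2\le n\le n_0$, and suppose that $h_W(x)=0$ for all $W$ in the list $\cW_K$ formed with $n_0$. If $\cE_{n-1}$ is negligible for every datum, then so is $\cE_n$.
\end{prop}

\begin{proof}
Suppose that some sequence $\cE_n$ is not negligible. In the special case, take it to be $\varsigma$-isotypic. By proposition \ref{klingen}(ii), its singular coefficients tend uniformly to zero. So there are $c$ and $j_N\to\infty$ such that $\cE_n$ is cuspidal modulo $\ga^{j_N}$ and nonzero modulo $\ga^c$.

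Apply lemma \ref{lift}, followed in the special case by a fixed integral multiple of the projector onto $\varsigma$. After increasing $c$, we obtain local homomorphisms
\[
\bT_N\longrightarrow A/\ga^{j_N-c}
\]
giving the eigenvalues of $\cE_n$. Here $\bT_N$ is a local Hecke algebra, generated by the $U_b$ and the operators at good split primes. It acts faithfully on a finite sum of cuspidal representations $\Pi$, which contain $\varsigma$ in the special case. The $U_b$ are units, and $\bT_N$ is reduced by the proof of lemma \ref{ordlem}.

\medskip
{\em Passing to the limit.} Let $\cR_N$ be the image of $\bT_N[G_K]$ in $\prod_\Pi\mathrm{End}(R_\Pi)$. The Galois image is an extension of a fixed finite group by a pro-$p$ group, and the number of ramified primes is bounded. So it has a bounded number of topological generators. All characteristic polynomials have coefficients in $\bT_N$. By Shirshov's height theorem, $\cR_N$ has a bounded number of generators as a $\bT_N$-module. Hence $\cR=\prod_N\cR_N$ is a finite module over $\bT=\prod_N\bT_N$.

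The limit of the homomorphisms above is a map $\bT\to A$. Choose a minimal prime of $\bT$ inside its kernel. It is the contraction of a prime of the overring $\prod_{(N,\Pi)}\overline\QQ_p$. The residue field $\Omega$ of that prime is an ultraproduct of copies of $\overline\QQ_p$. Choose a valuation ring $\cV\subset\Omega$ dominating the localization of $\bT$ at the kernel. Its residue field $\kappa'$ is algebraically closed, and we may assume that it contains $\kappa$.

Let $\bR$ be the ultraproduct of the $R_\Pi$, twisted by a lift to $\cV^\times$ of $\mu_x^{-1}$. We use this twist only for notation: one can equally keep $\bR$ untwisted and twist its reductions. It is a representation of the subgroup $\bG_K$ of $\bG$, with subspaces $F_v^+$ at $v\mid p$. By \L o\'s's theorem and the bound on the number of generators, the last assertion of lemma \ref{ordlem} holds for $\bR$. Since $\cR$ is finite over $\bT$, there are stable $\cV$-lattices in $\bR$. Their reductions have semisimplification $\Theta_x$.

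The local constituents of $\Theta$ at $v\mid p$ have degrees $0$, $1$ and $2$ in $\Psi$. Now $\Psi(G_{\QQ_p})$ has rank two and $x$ is general in a divisor. So no relation holds at $x$ between characters of different degrees. Also $V_x^+\not\cong V_x/V_x^+$, by Hypothesis B. Hence the determinant of $F_v^-$ forces the constituents of its reduction to be those of $\Theta^-_x$. None of them occurs in the reduction of $F_v^+$.

\medskip
{\em The extension.} The ring $\cV$ is henselian. By lifting an idempotent, we find a nonzero stable finitely generated $\cV$-module $\cL\subset\bR$ whose reduction $\overline\cL$ has only the trivial character as a simple quotient. Suppose that all constituents of $\overline\cL$ are powers of $\epsilon$. Then $\cL$ maps to zero in both spaces $F_v^-$, which is impossible.

So we can choose a quotient of $\overline\cL$ of minimal length having a constituent $W$ equal to $V_x$ or to some $(\det V_x)(j)$. Then $W$ is its socle and is a proper submodule. A submodule of length two is a non-split extension
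\[
0\longrightarrow W\longrightarrow\cM\longrightarrow\epsilon^{-i}\longrightarrow0,\qquad 0\le i\le n-2 .
\]
We check that its class in $H^1(K,W(i))$ satisfies the local conditions.

At $v\mid p$, the space $F_v^+$ induces a subspace of $\cM$ which maps onto $\epsilon^{-i}$. It meets $W$ in $V_x^+$ if $W=V_x$, and in $0$ otherwise. At the primes of $Q$ there is no condition. At $q\in\Sigma$ with $q\neq q_0$, the local cohomology vanishes because $x$ is general. At $q_0$, the type $\varsigma$ shows that the inertia invariants of $\bR$ have dimension at least that of the inertia invariants of $\Theta_x$. This dimension cannot drop under reduction or semisimplification, so equality holds at each stage. Hence taking inertia invariants is exact on the subquotients of $\overline\cL$, and the class is unramified.

Finally, $\mu_x\otimes\cM$ is a module over $\cR\otimes_\bT\kappa'$. The local conditions are linear and defined over $\kappa$. So there is also such a non-split extension over the finite-dimensional algebra $\cR\otimes_\bT\kappa$. A stable lattice in it, taken modulo $\ga^j$, is a module over $\cR_N$ for almost all $N$, because the number of generators is bounded. Thus its class is a limit of continuous classes unramified outside $S\cup\{p\}$, as in section 2(b). It gives a nonzero Selmer class over $\QQ$ for $W(i)$ or for $W(i)\otimes\chi_K$. Both modules are in $\cW_K$, which is a contradiction.
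\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
Take $n=n_0$ and $k_0=2n_0+3$. Suppose that $L_Q(x)=0$. By proposition \ref{bottom}, $\cE_1$ is negligible for every datum. By proposition \ref{descent}, the same holds for $\cE_2,\dots,\cE_{n_0}$. But the sections in proposition \ref{modp} are, for almost all $N$, a fixed $\Zb$-linear combination of data with a fixed value of $n$. They give forms with a unit coefficient, so this is impossible.
\end{proof}

\section{Forms of arbitrary weight}

Now let $f$ satisfy Hypothesis B and have any weight $k\ge1$. When $k=1$, we define $\theta^{an}_{f,t}$ by specializing the two-variable $p$-adic $L$-function, as in \cite[\S5]{GV}. The complex $\cC(f)=\cC_\emptyset(V)$ is defined as before. Since $\overline\rho$ is irreducible, it is given by a square matrix over $\Lambda$ in degrees $1$ and $2$. Let $C(f)$ be the determinant of this matrix.

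\begin{lemma}\label{char}
The group $S_{f,t}$ is $\Lambda$-cotorsion if and only if $C(f)\ne0$. In that case $C(f)$ generates the characteristic ideal of its dual.
\end{lemma}

\begin{proof}
Tensor $\cC(f)$ with the Pontryagin dual of $\Lambda$. The first cohomology group $\widetilde S$ of the result is dual to the cokernel of the transposed matrix. Let $S^{str}\subset S_{f,t}$ consist of the classes with trivial image in $H^1(\QQ_{\infty,p},\cA^-)$. By Shapiro's lemma, $\widetilde S$ is an extension of $S^{str}$ by $H^0(\QQ_{\infty,p},\cA^-)$, up to finite groups coming from the primes dividing $M$. This proves the first assertion.

If $C(f)\ne0$, then the second cohomology group vanishes. So the global-to-local map is surjective, and $S_{f,t}/S^{str}\cong H^1_{unr}(\QQ_{\infty,p},\cA^-)$. This group and $H^0(\QQ_{\infty,p},\cA^-)$ are either both finite, or both isomorphic to $\cA^-$ with trivial action of $\Gamma$.
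\end{proof}

\begin{prop}\label{all}
We have $\theta^{an}_{f,t}\sim C(f)$ in $\Lambda$.
\end{prop}

\begin{proof}
Take a Hida family of tame level $M$ through $f$. Its ring of coefficients is a domain, finite over the weight algebra. So it has points $f_j$ of weight $k+(p-1)p^j$ which converge to $f$ and are defined over a fixed ring $\cO$. By Hypothesis B, the family carries a free Galois module with a free filtration at $p$. For $q\mid M$, the inertia invariants of $T_{f_j}$ and $T_f$ have the same rank. Indeed, the Swan conductors agree, the rank can only go up under specialization, and $f$ is new at $q$.

Fix $a\geq1$. For $j$ large, $T_{f_j}$ and $T_f$ are isomorphic modulo $\varpi^a$, compatibly with the filtration and with the inertia invariants. Hence $C(f_j)$ is congruent modulo $\varpi^a$ to a unit times $C(f)$. The two-variable $p$-adic $L$-function specializes in weight at least two to the function formed with the canonical periods \cite{EPW}. So $\theta^{an}_{f_j,t}$ is congruent to a unit times $\theta^{an}_{f,t}$.

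The bound $k_0$ does not depend on $j$, and proposition \ref{large} applies to $f_j$ for large $j$. Therefore $\theta^{an}_{f,t}\equiv u_a\,C(f)\pmod{\varpi^a}$ with $u_a\in\Lambda^\times$. The result follows because $\Lambda^\times$ is compact.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm3}]
We have $\theta^{an}_{f,t}\ne0$ by Rohrlich's theorem \cite{Ro}. Apply proposition \ref{all} and lemma \ref{char}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm1} and corollary \ref{cor2}]
Choose $t$ so that $\varepsilon'\omega^{-t}$ is unramified. Let $f$ be the $p$-stabilized form of weight one attached to $\rho\otimes\omega^{-t}$ and that character. Hypothesis A implies Hypothesis B for $f$. By definition $\theta^{an}_{\chi,\varepsilon}=\theta^{an}_{f,t}$, and $X_{\chi,\varepsilon}(\QQ_\infty)$ is the dual of $S_{f,t}$. This module is torsion by \cite[Theorem 2]{GV}. So theorem \ref{thm1} follows from lemma \ref{char} and proposition \ref{all}.

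By \cite[Propositions 3.1 and 4.1]{GV}, the $\Gamma^{p^n}$-invariants of $S_{f,t}$ are finite if $\varepsilon'\ne1$. If $\varepsilon'=1$, they have corank one and $\Gamma$ acts trivially up to a finite group. This gives the corollary.
\end{proof}

\begin{remark}
Proposition \ref{all} holds in weight one even if $p$ divides the order of the image of $\rho$. Only Hypothesis B is needed.
\end{remark}

\begin{remark}
Theorem \ref{thm1} determines $\theta^{an}_{\chi,\varepsilon}$ only up to a unit of $\Lambda$. It does not identify its values with logarithms of Stark units. Nor does it determine the order of the trivial zero, or show that the $\mu$-invariant vanishes. Those questions are not addressed here.
\end{remark}

\end{document}
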